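\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\rk}{\operatorname{rk}}

\title[Recognition of the $4$-sphere up to homeomorphism]{Recognition of the $4$-Sphere up to Homeomorphism is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We reduce the word problem of an arbitrary finitely presented group, in polynomial time, to the triviality problem for balanced presentations. Two generators and two relators suffice. It follows that, for every closed connected PL $4$-manifold $Z$, no algorithm recognises $Z$ up to homeomorphism, and no algorithm recognises $Z\cs(S^2\times S^2)$ up to PL homeomorphism. In particular, $S^4$ is topologically unrecognisable and $S^2\times S^2$ is PL-unrecognisable. We also prove that PL recognition of $Z$ itself is coNP-hard. Whether PL recognition of $S^4$ is decidable remains open.
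\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Fix a closed PL manifold $X$. The \emph{topological recognition problem} for $X$ is to decide whether a given triangulated closed manifold is homeomorphic to $X$. The \emph{PL recognition problem} asks the same question for PL homeomorphism. We call $X$ \emph{topologically unrecognisable}, or \emph{PL-unrecognisable}, when the corresponding problem is undecidable. In dimension four, PL homeomorphism and diffeomorphism give the same classification.

Closed manifolds of dimension at most three can be recognised; see \cite{Kuperberg}. By work of Novikov, no closed manifold of dimension at least five can be; see \cite{CL}. In dimension four, Markov \cite{Markov} produced an unrecognisable manifold, and later work has sought the least $n$ for which $\cs_n(S^2\times S^2)$ is unrecognisable. In the topological category the value $n=14$ \cite{CL} was lowered to $12$ by Gordon \cite{Gordon}, to $9$ by Tancer \cite{Tancer}, and to $7$ by Kegel--Li--Ren \cite{KLR}. In the PL category Kegel--Li--Ren obtain $n=9$, and report that Gordon has obtained $n=8$ in forthcoming work. The case of the $4$-sphere is Problem~4.53 in \cite{K3}.

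For smaller targets, Burke \cite{Burke} proved that PL recognition of $Z\cs_2(S^2\times S^2)$ is PSPACE-hard for every closed connected PL $4$-manifold $Z$. His argument does not give undecidability, and it reaches neither $S^2\times S^2$ nor $S^4$.

Our main result replaces PSPACE-hardness by undecidability and removes one of the two stabilisations. In the topological category it removes both. Thus $\cs_n(S^2\times S^2)$ is topologically unrecognisable for every $n\geq0$, and PL-unrecognisable for every $n\geq1$. In the remaining case, PL recognition of $S^4$, we prove coNP-hardness but not undecidability.

The number of summands in these constructions is governed by the excess of relators over generators in a family of presentations with undecidable triviality problem. Magnus asked whether triviality is decidable when the excess is zero, that is, for \emph{balanced} presentations; see \cite{Bridson}. The least excess previously known to give undecidability was seven \cite{KLR}. We answer Magnus's question in the negative.

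The reduction has two steps. Put $a=s^3$ and $b=s^2$. We first encode the word problem of a given group by finitely many relations, each saying that a conjugate of $a$ commutes with a conjugate of $b$. We then adjoin the Baumslag--Solitar relation $\tau^{-1}s^2\tau=s^3$ and assemble all of these commutators into one word $g$, placing each at two different powers of $\tau$. If $g$ commutes with $\tau$, then one copy of each commutator forces its square to be trivial and the other forces its cube to be trivial. In this way a single relation does the work of arbitrarily many. Copies of the trefoil group supply the commutation relations that we need while keeping the presentation balanced.

Several of the ingredients have precedents. The passage from presentations to manifolds is Markov's, and we quote it in the polynomial-time form proved in \cite{Burke}. Its application to balanced presentations through Freedman's theorem is pointed out in \cite{Bridson,Tancer}. Bridson \cite{Bridson} and Lishak \cite{Lishak} built balanced presentations from groups of deficiency one, and Section~\ref{sec:conp} follows Bridson's scheme. Miller and Schupp \cite{MS} used the fact that a word of $\tau$-exponent zero commutes with a power of $s$. Coprime orders and periods were used to save relators by Hog--Lustig--Metzler \cite{HLM} and by Kanenobu \cite{Kanenobu}. Our use of a wreath product is in the spirit of \cite{NN}.

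\subsection*{Organisation of the paper}
Section~\ref{sec:prelim} collects conventions and quoted results, and Section~\ref{sec:statements} states the theorems. Sections~\ref{sec:input}--\ref{sec:presentation} construct the balanced presentations. Section~\ref{sec:two} reduces them to two generators; the topological results do not depend on it. Section~\ref{sec:conp} constructs the family used for coNP-hardness, and Section~\ref{sec:proof} proves the main theorem. Section~\ref{sec:remarks} discusses the PL $4$-sphere.

\section{Preliminaries}
\label{sec:prelim}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$, and denote the cyclic group of order $n$ by $C_n$. A presentation $P$ defines a group $G(P)$ and a $2$-complex $K(P)$. We use the embedding and normal form theorems for amalgamated products and HNN extensions \cite[Chapter~IV]{LS}. We also use Grushko's theorem, $\rk(G*H)=\rk G+\rk H$, where $\rk$ is the least number of generators.

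\subsection*{Andrews--Curtis conventions}
The \emph{AC moves} invert a relator, conjugate a relator, multiply one relator by another, or permute the relators. Following \cite{Burke}, a presentation is \emph{$k$-AC-trivial} if these moves turn its list of relators into the list of generators followed by $k$ empty words. AC moves can replace a relator by any word equal to it modulo the other relators \cite[Lemma~2]{Burke}.

\subsection*{From presentations to manifolds}
Let $W(P)$ be the $4$-dimensional handlebody with one $0$-handle, a $1$-handle for each generator of $P$, and a $0$-framed $2$-handle for each relator, as in \cite[\S7]{Burke}. Let $X(P)$ be its double. This is a closed connected orientable PL $4$-manifold with $\chi(X(P))=2\chi(K(P))$.

\begin{theorem}[{\cite[Lemmas 11, 12, 16 and \S9]{Burke}}]
\label{thm:double}
Fix a triangulated closed connected PL $4$-manifold $Z$, and let $P$ be a finite presentation with at least one generator.
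\begin{enumerate}[label=\textup{(\roman*)}]
\item A triangulation of $X(P)\cs Z$ can be computed from $P$ in polynomial time.
\item $\pi_1(X(P))\cong G(P)$.
\item If $P$ is $k$-AC-trivial, then $X(P)\cong_{\PL}\cs_k(S^2\times S^2)$. For $k=0$ this means $S^4$.
\end{enumerate}
\end{theorem}

\subsection*{Complexity}
Hardness always refers to polynomial-time many-to-one reductions. A problem is \emph{RE-hard} if every recursively enumerable language reduces to it. Such a problem is undecidable, and is also PSPACE-hard. We start from two known hardness results.

\begin{theorem}[Novikov--Boone; see {\cite[Chapter~12]{Rotman}}]
\label{thm:boone}
Every recursively enumerable language reduces in polynomial time to the word problem of some finitely presented group.
\end{theorem}

Indeed, in Boone's construction the word attached to an input of the Turing machine is obtained by substituting that input into a fixed template.

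\begin{theorem}[Plaisted {\cite{Plaisted}}]
\label{thm:plaisted}
Given $N\geq1$ and $f_1,\dots,f_k\in\ZZ[T]$, it is coNP-hard to decide whether $T^N-1$ divides $f_1\cdots f_k$. Here each polynomial is given by its list of nonzero terms, and all integers are written in binary.
\end{theorem}

\subsection*{The trefoil group}
The substitution $q=rp$ relates the two presentations
\[
B=\langle r,p\mid rpr=prp\rangle=\langle r,q\mid rqr=q^2\rangle .
\]
Note that setting $r=1$ forces $p=q=1$.

\begin{lemma}
\label{lem:trefoil}
In $B$, the element $q^3$ is central, and $r,q^3$ form a basis of a subgroup $\ZZ^2$. The elements $r,p^4$ form a basis of a free subgroup.
\end{lemma}

\begin{proof}
The relation reads $(rq)^2=q^3$, so $q^3$ commutes with the generators $rq$ and $q$. In $B/\langle q^3\rangle\cong C_2*C_3$ the element $r=(rq)q^{-1}$ has infinite order. The map $B\to\ZZ$ given by $r\mapsto1$, $q\mapsto2$ shows that $q^3$ has infinite order. This proves the first sentence. For the second, map $r$ to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $p$ to $\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$. The images of $r$ and $p^4$ are simultaneously conjugate to $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-2&1\end{smallmatrix}\right)$, which freely generate Sanov's free group.
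\end{proof}

\section{Main statements}
\label{sec:statements}

The input to a recognition problem is a triangulation promised to represent a closed PL $4$-manifold. All our reductions keep this promise.

\begin{theorem}
\label{thm:main}
Let $Z$ be any closed connected PL $4$-manifold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Topological recognition of $Z$ is RE-hard.
\item PL recognition of $Z\cs(S^2\times S^2)$ is RE-hard.
\item PL recognition of $Z$ is coNP-hard.
\end{enumerate}
In particular, $S^4$ is topologically unrecognisable and $S^2\times S^2$ is PL-unrecognisable.
\end{theorem}

Parts (i) and (ii) rest on the following algebraic result. We write $P^+$ for the presentation $P$ with one empty relator added.

\begin{theorem}
\label{thm:balanced}
Let $Q$ be a finitely presented group. There is a polynomial-time algorithm sending each word $w$ in the generators of $Q$ to a balanced presentation $P_w$ of a perfect group, such that
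\[
w=1\text{ in }Q\quad\Longleftrightarrow\quad G(P_w)=1 .
\]
If $w=1$ in $Q$, then $P_w^+$ is $1$-AC-trivial.
\end{theorem}

The complex $K(P_w)$ is acyclic, so it is contractible exactly when $G(P_w)=1$. Theorem~\ref{thm:boone} therefore gives the following.

\begin{corollary}
Triviality of the group given by a balanced presentation is undecidable. Contractibility of finite $2$-complexes is undecidable.
\end{corollary}

\begin{theorem}
\label{thm:two}
Theorem~\ref{thm:balanced} holds with presentations having two generators and two relators. Moreover, there is a two-generator two-relator group with unsolvable word problem.
\end{theorem}

The previous bounds on the number of relators were ten for the triviality problem and nine for the word problem \cite{KLR}. Two is optimal, since both problems are decidable for one-relator presentations.

\section{The algebraic input from a finitely presented group}
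\label{sec:input}

Fix $Q=\langle x_1,\dots,x_k\mid\rho_1,\dots,\rho_\ell\rangle$. We may assume that every $x_i$ has infinite order. Otherwise, pass to $Q*\langle x\rangle$ with generators $x,xx_1,\dots,xx_k$; words are rewritten in linear time.

Take a letter $s$ and further letters $e_0,\dots,e_k,f_0,\dots,f_k,h$. We list the latter as $y_1,\dots,y_m$, where $m=2k+3$. Define
\begin{gather*}
a=s^3,\qquad b=s^2,\qquad z=s^6,\\
\alpha_i=a^{e_i},\qquad \beta_i=b^{f_i},\qquad d_i=[\alpha_i,\beta_i]\qquad(0\leq i\leq k).
\end{gather*}
For a word $w$ in $x_1,\dots,x_k$, let $w(d)$ be the result of substituting $d_i$ for $x_i$, and put
\[
\gamma_w=[w(d),d_0],\qquad v_w=[\gamma_w,h].
\]
Consider the relations
\begin{align}
[\alpha,\beta^{s^l}]&=1
&&\bigl(\alpha\in\{\alpha_i,\alpha_i^{\beta_i}\},\ \ \beta\in\{\beta_j,\beta_j^{\alpha_j}\},\ \ 0\leq i,j\leq k,\ \ l\in\{2,3,5\}\bigr),\tag{R1}\\
[a,b^{\rho_j(d)}]&=1
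&&(1\leq j\leq\ell).\tag{R2}
\end{align}
Each says that a conjugate of $a$ commutes with a conjugate of $b$. After conjugating, we may write the entire list as
\[
t_j:=[a,b^{u_j}]=1\qquad(1\leq j\leq n),
\]
where $u_1,\dots,u_n$ are words in $s,y_1,\dots,y_m$ that do not depend on $w$.

\begin{lemma}
\label{lem:yes}
Suppose that $s,y_1,\dots,y_m$ are elements of a group in which $t_1=\dots=t_n=1$. If $w=1$ in $Q$, then $\gamma_w=v_w=1$ in this group.
\end{lemma}

\begin{proof}
Let $D=\langle d_0,\dots,d_k\rangle$. Since
\[
d_i=\alpha_i^{-1}\alpha_i^{\beta_i}=(\beta_i^{\alpha_i})^{-1}\beta_i,
\]
the relations (R1) show that $D$ commutes elementwise with $D^{s^2}$, $D^{s^3}$ and $D^{s^5}$. Put $\rho=\rho_j(d)\in D$. By (R2), the element $a$ commutes with $b^{-1}b^\rho=(\rho^{b})^{-1}\rho$. Hence $(\rho^b)^{-1}\rho=(\rho^{ba})^{-1}\rho^a$, that is,
\[
\rho=\rho^{s^2}\,(\rho^{s^5})^{-1}\,\rho^{s^3}.
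\]
The right-hand side commutes with $D$, so $\rho$ is central in $D$. Thus $x_i\mapsto d_i$ defines a homomorphism from $Q$ to the quotient of $D$ by its centre. If $w=1$ in $Q$, then $w(d)$ is central in $D$, and so $\gamma_w=1$ and $v_w=1$.
\end{proof}

\begin{lemma}
\label{lem:no}
Suppose that $w\neq1$ in $Q$. There is a group $L$ with elements $s,y_1,\dots,y_m,\zeta$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $z$ and $\zeta$ are central, and $s,\zeta$ form a basis of a subgroup $\ZZ^2$;
\item no nonzero power of any $y_i$ lies in $\langle s,\zeta\rangle$;
\item $t_1=\dots=t_n=1$ and $v_w=\zeta$;
\item $\gamma_{w'}\neq1$ for every word $w'$ that is nontrivial in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $Q*\langle x_0\rangle$. For $i=0,\dots,k$ in turn, amalgamate with a copy $\langle\bar\alpha_i\rangle*\langle\bar\beta_i\rangle$ of $C_2*C_3$ along the infinite cyclic subgroups generated by $x_i$ and $[\bar\alpha_i,\bar\beta_i]$. Call the result $H$.

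Form the wreath product $H^6\rtimes\langle\sigma\rangle$, where $\sigma$ has order six and permutes the factors cyclically. Identify $H$ with the first factor. Let $L_1$ be the HNN extension of the wreath product with stable letters $e_i,f_i$ and relations
\[
(\sigma^3)^{e_i}=\bar\alpha_i,\qquad(\sigma^2)^{f_i}=\bar\beta_i\qquad(0\leq i\leq k).
\]
These identify cyclic subgroups of equal order. Put $L_2=L_1\times\langle\lambda\rangle\times\langle\zeta\rangle$, with $\lambda$ and $\zeta$ of infinite order, and set $s=\sigma\lambda$. Then
\[
z=\lambda^6,\qquad\alpha_i=\bar\alpha_i\lambda^3,\qquad\beta_i=\bar\beta_i\lambda^2,\qquad d_i=x_i .
\]
The relations (R1) hold because $H$ commutes with $H^{\sigma^l}$ for $l\in\{2,3,5\}$. The relations (R2) hold because $\rho_j(d)=1$. If $w'\neq1$ in $Q$, then $\gamma_{w'}=[w',x_0]$ has infinite order in $Q*\langle x_0\rangle$.

In particular, $\gamma_w,\lambda,\zeta$ form a basis of a subgroup $\ZZ^3$ of $L_2$. Let $L$ be the HNN extension of $L_2$ with stable letter $h$ and relations
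\[
\gamma_w^h=\gamma_w\zeta,\qquad\lambda^h=\lambda,\qquad\zeta^h=\zeta .
\]
Then $\lambda$ and $\zeta$ remain central and $v_w=\zeta$. This proves (i), (iii) and (iv). Each $y_i$ is a stable letter, and its exponent sum is a homomorphism $L\to\ZZ$ vanishing on $s$ and $\zeta$. This proves (ii).
\end{proof}

\section{The Baumslag--Solitar gadget}
\label{sec:gadget}

We now show that one commutation relation can imply all of the relations $t_j=1$.

\begin{theorem}
\label{thm:gadget}
Let $G$ be a group containing elements $s,\tau$ with $(s^2)^\tau=s^3$, and put $a=s^3$, $b=s^2$, $z=s^6$. Let $u_1,\dots,u_n,v\in G$ commute with $z$, and put $t_j=[a,b^{u_j}]$. Define
\begin{equation}
\label{eq:g}
g_0=v,\qquad g_j=t_j^{\tau^{-j}}\cdot g_{j-1}\cdot(u_jt_ju_j^{-1})^{\tau^{j}}\qquad(1\leq j\leq n).
\end{equation}
If $g_n$ commutes with $\tau$, then $t_1=\dots=t_n=1$, and hence $g_n=v$.
\end{theorem}

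\begin{proof}
For $j\geq1$ and $N\in\ZZ$, the relation gives $(s^{2^jN})^{\tau^j}=s^{3^jN}$. So for every $x\in G$,
\begin{align}
x^{\tau^{j}}\text{ commutes with }s^{3^jN}&\quad\Longleftrightarrow\quad x\text{ commutes with }s^{2^jN},\label{eq:up}\\
x^{\tau^{-j}}\text{ commutes with }s^{2^jN}&\quad\Longleftrightarrow\quad x\text{ commutes with }s^{3^jN}.\label{eq:down}
\end{align}
Both $t_j$ and $u_jt_ju_j^{-1}$ commute with $s^6$. Taking $N=2$ in \eqref{eq:down} and $N=3$ in \eqref{eq:up}, we see that the left factor of $g_j$ in \eqref{eq:g} commutes with $s^{2^{j+1}}$, and that the right factor commutes with $s^{3^{j+1}}$. By induction, $g_j$ commutes with $s^{6^{j+1}}$ for every $j\geq0$.

The centraliser of $g_n$ therefore contains $\tau$ and $s^{6^{n+1}}$. A subgroup containing $\tau$ and one of $s^{2N},s^{3N}$ contains the other, and so contains $s^N$. Removing one prime factor at a time, we conclude that $g_n$ commutes with $s$.

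Suppose now that $g_j$ commutes with $s$, where $j\geq1$. We claim that $t_j=1$.

The element $s^{2^j3^{j+1}}$ commutes with $g_j$, with $g_{j-1}$ and with the right factor in \eqref{eq:g}. It therefore commutes with the left factor. By \eqref{eq:down}, $t_j$ commutes with $s^{3^{2j+1}}$. Since $3^{2j+1}\equiv3\pmod6$, it follows that $t_j$ commutes with $a$.

Likewise, $s^{3^j2^{j+1}}$ commutes with $g_j$, with $g_{j-1}$ and with the left factor, and hence with the right factor. By \eqref{eq:up}, $u_jt_ju_j^{-1}$ commutes with $s^{2^{2j+1}}$. Since $2^{2j+1}\equiv2\pmod6$, it commutes with $b$. So $t_j$ commutes with $c:=b^{u_j}$.

We have $t_j=[a,c]$ and $a^2=c^3=z$. Consequently
\[
1=[a^2,c]=t_j^{\,a}\,t_j=t_j^2,\qquad
1=[a,c^3]=t_j\,t_j^{\,c}\,t_j^{\,c^2}=t_j^3 .
\]
Thus $t_j=1$, as claimed. It follows that $g_{j-1}=g_j$ commutes with $s$, and downward induction on $j$ completes the proof.
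\end{proof}

\section{The balanced presentation associated to a word}
\label{sec:presentation}

Take generators $s,q_0,q_1,\dots,q_m$, and use the abbreviations
\[
\tau=q_0^3,\qquad y_i=q_i^3\quad(1\leq i\leq m).
\]
Let $g$ be the word $g_n$ of \eqref{eq:g}, formed from the words $u_1,\dots,u_n$ and $v=v_w$ of Section~\ref{sec:input}. Define $P_w$ to have these generators and the relations
\begin{align}
\tau^{-1}s^2\tau&=s^3,\tag{P1}\\
g\,q_0\,g&=q_0^2,\tag{P2}\\
z\,q_i\,z&=q_i^2\qquad(1\leq i\leq m).\tag{P3}
\end{align}
There are $m+2$ generators and $m+2$ relations. Only $v_w$ depends on $w$, so $P_w$ has length $O(|w|+1)$ and can be written down in polynomial time.

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
In the abelianisation, (P1) kills $s$ and then (P3) kills $q_1,\dots,q_m$. The word $g$ is a product of conjugates of commutators, so (P2) kills $q_0$. Hence $G(P_w)$ is perfect.

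By Lemma~\ref{lem:trefoil}, relation (P3) makes $y_i$ commute with $z$, and (P2) makes $\tau$ commute with $g$. Theorem~\ref{thm:gadget} now shows that, for every $w$,
\begin{equation}
\label{eq:consequence}
t_1=\dots=t_n=1\quad\text{and}\quad g=v_w\qquad\text{in }G(P_w).
\end{equation}

Suppose that $w=1$ in $Q$. Then $g=1$ by Lemma~\ref{lem:yes}, so (P2) gives $q_0=1$. Now (P1) gives $s=1$, and (P3) gives $q_i=1$. Thus $G(P_w)$ is trivial.

In this case AC moves can replace the empty relator of $P_w^+$ by $q_0$, since $q_0$ is a consequence of the other relators. Modulo $q_0$, the relator (P1) is $s^{-1}$, so it can be replaced by $s$. Similarly, the relators (P3) can then be replaced by $q_1,\dots,q_m$. Every generator is now a relator, so (P2) can be replaced by the empty word. Hence $P_w^+$ is $1$-AC-trivial.

Suppose instead that $w\neq1$ in $Q$, and take $L$ from Lemma~\ref{lem:no}. Let $E$ be the HNN extension of $L$ with stable letter $\tau$ and relations
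\[
(s^2)^\tau=s^3,\qquad\zeta^\tau=\zeta .
\]
This is legitimate because $(s^2,\zeta)$ and $(s^3,\zeta)$ are bases of subgroups $\ZZ^2$. In $E$ every $t_j$ is trivial, so the word \eqref{eq:g} evaluates to $g=v_w=\zeta$. The pair $(\zeta,\tau)$ is a basis of a subgroup $\ZZ^2$, as the exponent sum in $\tau$ shows. By Lemma~\ref{lem:no}(i) and (ii), so is each pair $(z,y_i)$.

For each of these $m+1$ pairs in turn, amalgamate with a copy of $B$, identifying the pair with $(r,q^3)$. Lemma~\ref{lem:trefoil} shows that $E$ embeds in the resulting group. Let $q_0,\dots,q_m$ be the corresponding copies of $q$. Then $q_0^3=\tau$ and $q_i^3=y_i$, and (P1)--(P3) all hold. Since $s\neq1$ in this group, $G(P_w)$ is nontrivial.
\end{proof}

\section{Two generators and two relators}
\label{sec:two}

The relations (P3) serve only to provide elements $y_i$ commuting with $z$. Such elements already exist in the Baumslag--Solitar group. Put
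\[
s_-=\tau s\tau^{-1},\qquad s_+=\tau^{-1}s\tau .
\]
Relation (P1) gives $s_-^3=s^2$ and $s_+^2=s^3$, so $s_-$ and $s_+$ commute with $z$. Define
\[
\kappa_\pm(j)=s_\pm(ss_\pm)^j\quad(j\geq1),\qquad
W_i=\prod_{j=20i+1}^{20i+20}\kappa_-(j)\,\kappa_+(j)\quad(1\leq i\leq m).
\]
Let $P'_w$ have generators $s,q_0$ and relations (P1) and (P2), where $\tau=q_0^3$ as before but $y_i$ now abbreviates $W_i$.

\begin{lemma}
\label{lem:sc}
The group $L$ of Lemma~\ref{lem:no} embeds in a group $E'$ with an element $\tau$ such that $(s^2)^\tau=s^3$, the pair $(\zeta,\tau)$ is a basis of a subgroup $\ZZ^2$, and $W_i=y_i$ for every $i$.
\end{lemma}

\begin{proof}
For the moment treat $s_\pm$ as new letters, and put
\[
T_-=\langle s_-,s\mid s_-^3=s^2\rangle\times\langle\zeta\rangle,\qquad
T_+=\langle s,s_+\mid s^3=s_+^2\rangle\times\langle\zeta\rangle .
\]
Let $\Pi$ be the free product of $T_-$, $L$ and $T_+$, amalgamated along $A=\langle s,\zeta\rangle\cong\ZZ^2$. The subgroups $A_-=\langle s^2,\zeta\rangle$ and $A_+=\langle s^3,\zeta\rangle$ are central in $T_-$ and $T_+$ respectively, and $A_-\cap A_+=\langle z,\zeta\rangle$ is central in $\Pi$. We have $T_\pm/A_\pm\cong C_2*C_3$, with $A/A_\pm$ as one of the two factors. Normal forms in this free product give two facts.
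\begin{enumerate}[label=\textup{(\alph*)}]
\item The double cosets $A\kappa_\pm(j)^{\varepsilon}A$, for $j\geq1$ and $\varepsilon\in\{1,-1\}$, are pairwise distinct.
\item If $\kappa\in T_\pm\setminus A$ and $c\in A$ satisfy $c^\kappa\in A$, then $c\in A_\pm$.
\end{enumerate}

By Lemma~\ref{lem:no}(ii), each word $y_i^{-1}W_i$ is cyclically reduced of syllable length $41$. We check that the symmetrised set generated by these words satisfies $C'(1/6)$ over $\Pi$, in the sense of \cite[\S V.11]{LS}. Each member of this set is a cyclic permutation of some $(y_i^{-1}W_i)^{\pm1}$, conjugated by an element of the factor containing its first syllable.

Suppose that two members $R_1,R_2$ have a common initial segment of syllable length at least seven. Their normal forms can then be chosen to agree in the first six syllables. At most one of the syllables in positions $2,\dots,6$ lies in $L$. So two consecutive ones lie in $T_-$ and $T_+$, in some order. By (a), these determine a single cyclic permutation $R=\kappa\kappa'\cdots$ of a single word $(y_i^{-1}W_i)^{\pm1}$. We can thus write $R_1=\omega_1R\omega_1^{-1}$ and $R_2=\omega_2R\omega_2^{-1}$, where $\omega_1,\omega_2$ are the segments preceding $\kappa$, and
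\[
\omega_1A=\omega_2A,\qquad\omega_1\kappa A=\omega_2\kappa A,\qquad\omega_1\kappa\kappa'A=\omega_2\kappa\kappa'A .
\]
Put $c=\omega_1^{-1}\omega_2$. Then $c$, $c^\kappa$ and $c^{\kappa\kappa'}$ all lie in $A$. By (b), $c$ commutes with $\kappa$, and a second application gives $c\in A_-\cap A_+$. So $c$ is central and $R_1=R_2$. Pieces therefore have length at most $6<41/6$, as required.

Under $C'(1/6)$, every factor embeds in the quotient \cite[Theorem~V.11.2]{LS}. Thus $T_-$, $L$ and $T_+$ embed in the quotient of $\Pi$ by the relations $y_i=W_i$. Let $E'$ be the HNN extension of this quotient, with stable letter $\tau$, along the isomorphism $T_-\to T_+$ given by $s_-\mapsto s$, $s\mapsto s_+$, $\zeta\mapsto\zeta$. In $E'$ we have $s_-=\tau s\tau^{-1}$, $s_+=\tau^{-1}s\tau$ and $(s^2)^\tau=s_+^2=s^3$. Finally, $\tau$ commutes with $\zeta$, and its exponent sum shows that they generate $\ZZ^2$.
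\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Each $W_i$ commutes with $z$ in $G(P'_w)$, so \eqref{eq:consequence} holds there. The proofs of perfectness, and of triviality and $1$-AC-triviality when $w=1$, are those of Section~\ref{sec:presentation} with (P3) omitted. If $w\neq1$, amalgamate $E'$ with $B$ along $(\zeta,\tau)=(r,q^3)$, and put $q_0=q$. Here $g=\zeta$, so (P1) and (P2) hold, and $s\neq1$. This proves the first assertion.

For the second, take $Q$ with unsolvable word problem and fix a word $w\neq1$. For an arbitrary word $w'$, we claim that $\gamma_{w'}=1$ in $G(P'_w)$ if and only if $w'=1$ in $Q$. If $w'=1$, this follows from \eqref{eq:consequence} and Lemma~\ref{lem:yes}. If $w'\neq1$, then $\gamma_{w'}$ is nontrivial in the amalgam just constructed, by Lemma~\ref{lem:no}(iv). Hence $G(P'_w)$ has unsolvable word problem.
\end{proof}

\section{Balanced presentations with Andrews--Curtis control}
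\label{sec:conp}

For PL recognition without stabilisation, we need presentations that are $0$-AC-trivial in the yes-case. The notation of this section is independent of Sections~\ref{sec:input}--\ref{sec:two}.

\begin{proposition}
\label{prop:conp}
There is a polynomial-time algorithm sending an instance $(N,f_1,\dots,f_k)$ of the problem in Theorem~\ref{thm:plaisted} to a balanced presentation $P$ with the following property. If $T^N-1$ divides $f=f_1\cdots f_k$, then $P$ is $0$-AC-trivial. Otherwise $G(P)$ is nontrivial.
\end{proposition}

\begin{proof}
Write $\|\cdot\|$ for the sum of the absolute values of the coefficients. Let $J$ be least such that $\Lambda:=2^J\geq2+\prod_l\|f_l\|$, and put $M=\Lambda^N-1$. The remainder $\bar f$ of $f$ modulo $T^N-1$ has $\|\bar f\|\leq\Lambda-2$. Hence $|\bar f(\Lambda)|<M$, and $\bar f(\Lambda)=0$ only if $\bar f=0$. Since $f(\Lambda)\equiv\bar f(\Lambda)\pmod M$, we obtain
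\[
T^N-1\text{ divides }f\quad\Longleftrightarrow\quad M\text{ divides }f(\Lambda).
\]

Let $S=\langle s,\tau\mid s^\tau=s^2\rangle$. A \emph{gate} is a new generator, together with a relation equating it to a product of at most two earlier generators or their inverses. If $f_l=\sum_j c_jT^{n_j}$, then in $S$ we have
\[
s^M=s^{\tau^{JN}}s^{-1},\qquad
s^{if_l(\Lambda)}=\prod_j\bigl((s^i)^{\tau^{Jn_j}}\bigr)^{c_j}\quad(i\in\ZZ).
\]
Apply the second formula for $l=1,\dots,k$ in turn, computing powers by repeated squaring. This produces, in polynomial time, a list of gates that includes generators $\mu=s^M$ and $\nu=s^{f(\Lambda)}$.

Adjoin also a generator $q$ with the relation $\mu q\mu=q^2$. The resulting presentation has one more generator than relations. It presents the amalgam $G_0$ of $S$ and $B$ along $\mu=r$. Put $y=q^3$ and $v=[y,\nu]$. We obtain the balanced presentation $P$ by adding a generator $p$ and the two relations
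\[
vpv=pvp,\qquad\tau=p^4 .
\]

Suppose that $M$ divides $f(\Lambda)$. Then $\nu\in\langle\mu\rangle$, so $v=1$ in $G_0$ by Lemma~\ref{lem:trefoil}. Using only the relators of $G_0$, AC moves replace the first new relator by $p$. The remaining relators can then be replaced, in order, by $\tau$, by $s$, by the gates, and by $q$. Thus $P$ is $0$-AC-trivial.

Suppose that $M$ does not divide $f(\Lambda)$, so that $\nu\notin\langle\mu\rangle$. Consider a reduced word in $v$ and $\tau$ that involves $v$, and expand $v=y^{-1}\nu^{-1}y\nu$. The element of $S$ between consecutive letters $y^{\pm1}$ either equals $\nu^{\pm1}$ or has nonzero exponent sum in $\tau$. In neither case does it lie in $\langle\mu\rangle$. Also $y\notin\langle\mu\rangle$, by Lemma~\ref{lem:trefoil}. So the word is nontrivial in $G_0$, by the normal form theorem. As $\tau$ has infinite order, $v$ and $\tau$ freely generate a free group. By Lemma~\ref{lem:trefoil}, $G(P)$ is then the amalgam of $G_0$ with a second copy of $B$ along $(v,\tau)=(r,p^4)$. In particular it is nontrivial.
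\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

Fix a triangulation of $Z$. By Theorem~\ref{thm:double}(i), each manifold below can be triangulated in polynomial time. One observation handles every no-instance. If $G(P)\neq1$, then Theorem~\ref{thm:double}(ii), van Kampen's theorem and Grushko's theorem give
\[
\rk\pi_1\bigl(X(P)\cs Z\bigr)=\rk G(P)+\rk\pi_1(Z)>\rk\pi_1(Z).
\]
So $X(P)\cs Z$ is homeomorphic neither to $Z$ nor to $Z\cs(S^2\times S^2)$.

Given a recursively enumerable language, choose $Q$ as in Theorem~\ref{thm:boone}. To prove (i), send a word $w$ to $X(P_w)\cs Z$. If $w\neq1$ in $Q$, then $G(P_w)\neq1$ and the observation applies. If $w=1$, then $X(P_w)$ is simply connected. Its Euler characteristic is two, because $P_w$ is balanced. It is therefore a homotopy $4$-sphere, and so is homeomorphic to $S^4$ by Freedman's theorem \cite{Freedman}. Hence
\[
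w=1\text{ in }Q\quad\Longleftrightarrow\quad X(P_w)\cs Z\text{ is homeomorphic to }Z .
\]

To prove (ii), send $w$ to $X(P_w^+)\cs Z$. If $w\neq1$, the observation applies again. If $w=1$, then $P_w^+$ is $1$-AC-trivial, and $X(P_w^+)\cong_{\PL}S^2\times S^2$ by Theorem~\ref{thm:double}(iii). Hence
\[
w=1\text{ in }Q\quad\Longleftrightarrow\quad X(P_w^+)\cs Z\cong_{\PL}Z\cs(S^2\times S^2).
\]

To prove (iii), send an instance of the problem in Theorem~\ref{thm:plaisted} to $X(P)\cs Z$, with $P$ as in Proposition~\ref{prop:conp}. In a yes-instance $X(P)\cong_{\PL}S^4$, by Theorem~\ref{thm:double}(iii). In a no-instance the observation applies. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Remarks on the PL \texorpdfstring{$4$}{4}-sphere}
\label{sec:remarks}

Theorem~\ref{thm:main} settles topological recognition for every closed connected PL $4$-manifold. Among the PL targets $\cs_n(S^2\times S^2)$, it leaves decidability open only for $n=0$. Part (iii) shows that PL recognition of $S^4$ is not in NP unless $\mathrm{NP}=\mathrm{coNP}$.

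The obstacle to undecidability lies in the yes-case. When $w=1$, the manifold $X(P_w)$ is homeomorphic to $S^4$ and becomes standard after one stabilisation, but we have not shown that it is itself standard. Our proof that $g=1$ uses the relation (P2), and (P2) is also the relation that we wish to simplify. AC moves do not allow a relator to be simplified by its own consequences. The empty relator of $P_w^+$ provides somewhere else to record the conclusion. Nor can we appeal to the smooth Poincar\'e conjecture, to which counterexamples have recently been announced; see \cite{Verjovsky}.

There is, however, a conditional statement. If $K(P)$ $3$-deforms to a point, then $X(P)\cong_{\PL}S^4$ \cite{AC}. The stable Andrews--Curtis conjecture asserts that this happens for every balanced presentation of the trivial group. If that conjecture holds, or even if it holds just for the presentations $P_w$, then the reduction for part (i) shows that every closed connected PL $4$-manifold is PL-unrecognisable. Equivalently, an algorithm for PL recognition of any one such manifold would disprove the conjecture.

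\begin{thebibliography}{99}

\bibitem{AC}
J.~J. Andrews and M.~L. Curtis, \emph{Free groups and handlebodies}, Proc. Amer. Math. Soc. \textbf{16} (1965), 192--195.

\bibitem{K3}
R.~\.{I}. Baykur, R.~C. Kirby and D.~Ruberman (eds.), \emph{K3: A New Problem List in Low-Dimensional Topology}, Math. Surveys Monogr. \textbf{295}, Amer. Math. Soc., 2026.

\bibitem{Bridson}
M.~R. Bridson, \emph{The complexity of balanced presentations and the Andrews--Curtis conjecture}, arXiv:1504.04187.

\bibitem{Burke}
R.~A. Burke, \emph{PL recognition after two $S^2\times S^2$ stabilisations is PSPACE-hard}, arXiv:2609.15890.

\bibitem{CL}
A.~V. Chernavsky and V.~P. Leksine, \emph{Unrecognizability of manifolds}, Ann. Pure Appl. Logic \textbf{141} (2006), 325--335.

\bibitem{Freedman}
M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{Gordon}
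C.~McA. Gordon, \emph{On the homeomorphism problem for $4$-manifolds}, New Zealand J. Math. \textbf{52} (2021--22), 821--826.

\bibitem{HLM}
C.~Hog, M.~Lustig and W.~Metzler, \emph{Presentation classes, $3$-manifolds and free products}, in Geometry and Topology, Lecture Notes in Math. \textbf{1167}, Springer, 1985, 154--167.

\bibitem{Kanenobu}
T.~Kanenobu, \emph{Weak unknotting number of a composite $2$-knot}, J. Knot Theory Ramifications \textbf{5} (1996), 161--166.

\bibitem{KLR}
M.~Kegel, S.~Y. Li and Q.~Ren, \emph{Small undecidable groups and unrecognizable $4$-manifolds}, arXiv:2609.10461.

\bibitem{Kuperberg}
G.~Kuperberg, \emph{Algorithmic homeomorphism of $3$-manifolds as a corollary of geometrization}, Pacific J. Math. \textbf{301} (2019), 189--241.

\bibitem{Lishak}
B.~Lishak, \emph{Balanced finite presentations of the trivial group}, arXiv:1504.00418.

\bibitem{LS}
R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.

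\bibitem{Markov}
A.~A. Markov, \emph{Insolubility of the problem of homeomorphy}, in Proc. Internat. Congress Math. 1958, Cambridge Univ. Press, 1960, 300--306.

\bibitem{MS}
C.~F. Miller III and P.~E. Schupp, \emph{Some presentations of the trivial group}, in Groups, Languages and Geometry, Contemp. Math. \textbf{250}, Amer. Math. Soc., 1999, 113--115.

\bibitem{NN}
B.~H. Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem{Plaisted}
D.~A. Plaisted, \emph{New NP-hard and NP-complete polynomial and integer divisibility problems}, Theoret. Comput. Sci. \textbf{31} (1984), 125--138.

\bibitem{Rotman}
J.~J. Rotman, \emph{An Introduction to the Theory of Groups}, 4th ed., Springer, 1995.

\bibitem{Tancer}
M.~Tancer, \emph{Simpler algorithmically unrecognizable $4$-manifolds}, preprint, 2023.

\bibitem{Verjovsky}
A.~Verjovsky, \emph{Conditional consequences of the proposed exotic four-spheres for four-manifolds and solenoids}, arXiv:2612.09805.

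\end{thebibliography}

\end{document}
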